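\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{background}[theorem]{Background}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{On the Einstein relation for random walks among strictly stationary, uniformly elliptic conductances}}
\author{Claude}
\date{Autonomous unpublished manuscript}
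\maketitle

\begin{abstract}
The Einstein relation says that the mobility of a reversible random walk under a weak constant force equals its diffusivity. For uniformly elliptic conductances on $\Z^d$, it is known when the conductances are independent and identically distributed, and in the ergodic case when $d=1$. We show that in every dimension $d\ge2$ it is false in the ergodic case. In our examples the velocity exists for every strength of the force, and the mobility exists. The mobility is any prescribed number in $(0,1)$, while the diffusivity is arbitrarily close to $1/d$. The examples are absolutely regular, with any prescribed nonincreasing mixing rate $a(n)$ such that $\sum_k a(2^k)=\infty$. In the other direction, we prove a form of the Einstein relation whenever the strong mixing rate is $O((\log n)^{-p})$ for some $p>d$. The borderline mixing rates are therefore logarithmic.
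\end{abstract}

\noindent{\it Keywords:} Einstein relation; random conductances; strong mixing; absolute regularity

\section{Introduction}\label{sc1}

Throughout this paper, $d\ge2$. An ``environment'' is a random family of conductances on the nearest-neighbor edges of $\Z^d$ that is (i) strictly stationary, (ii) ergodic, and (iii) bounded above and below by positive constants.

The random walk in such an environment is a reversible Markov chain. By the work of Kipnis and Varadhan \cite{KV} and De Masi et al.\ \cite{DFGW}, it satisfies a central limit theorem with a covariance matrix $\Sigma$, the ``diffusivity''. No mixing assumption is needed for that. Now apply a force of strength $\lambda>0$ in a direction $u$, and suppose that the walk acquires a velocity $v(\lambda)$. The Einstein relation is the assertion that the ``mobility'' $\lim_{\lambda\to0+}v(\lambda)/\lambda$ equals $\Sigma u$.

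That relation has been conjectured for a wide range of reversible models; see \cite{GMP,GGN}. Lebowitz and Rost \cite{LR} showed by a general argument that it describes the displacement at times of order $\lambda^{-2}$. In the actual relation, time tends to infinity first, and much less is known. For independent conductances it was proved by Komorowski and Olla \cite{KO} in a special case, and by Gantert, Guo, and Nagel \cite{GGN} in general. For reversible diffusions with a finite range of dependence it is due to Gantert, Mathieu, and Piatnitski \cite{GMP}; see also \cite{MP} and the recent quantitative work of Bou-Rabee and Xu \cite{BX}. In dimension one, Lam and Depauw \cite{LD} treated ergodic conductances. Couillard and Scali \cite{CS} recently found a failure of the relation in a different model, with conductances that change in time.

To our knowledge, the following question has remained open. {\it Does the Einstein relation hold in every environment, as the central limit theorem does? If not, how much mixing does it require?}

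The answer to the first part is negative (Theorem \ref{thmA}). This is so even if the conductances take only two values, arbitrarily close to each other, and even if both the velocity and the mobility are assumed to exist.

For the second part, we measure the dependence between a cube of radius $n$ and the exterior of the concentric cube of radius $2n$. The rate $1/\log n$ does not suffice. The rate $(\log n)^{-p}$ with $p>d$ does suffice (Theorem \ref{thmB}).

The construction is modeled on that of Bradley \cite{Bradley}, who gave counterexamples to the central limit theorem for reversible Markov chains with nearly optimal mixing rates. He superposes independent ``building blocks'' whose scales are chosen recursively and very far apart. Each block is rarely active, but stays active for a long time once it starts. It therefore has little effect on the marginal law or the mixing rate, and yet controls the partial sums at its own scale. Our building blocks are sparse random families of long, thin funnels. They occupy too little volume to change $\Sigma$ appreciably. But the driven walk is caught by longer and longer funnels, and spends asymptotically all of its time in them.

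Section \ref{sc2} fixes notations and reviews the known facts that will be used. Section \ref{sc3} describes the counterexamples, and Section \ref{sc4} states the positive result. Section \ref{sc5} contains preliminary lemmas. The two theorems are proved in Sections \ref{sc6} and \ref{sc7}.

\section{Mixing conditions and random conductances}\label{sc2}

\begin{notations}
The coordinate vectors are $e_1,\dots,e_d$. The maximum norm is $|\cdot|$, and $Q(x,n):=\{y\in\Z^d:|y-x|\le n\}$, $Q(n):=Q(0,n)$. The cardinality of a set $S$ is $|S|$. The ``level'' of a site $x$ is $x_1$, and $x^\perp:=x-x_1e_1$. The upper density of a set $F$ of nonnegative integers is $\limsup_M|F\cap[0,M)|/M$. The letters $C,c$ denote positive constants that may change from line to line.

A ``configuration'' $\omega$ assigns a number $\omega_{xy}=\omega_{yx}\in[\kappa,1/\kappa]$ to each edge, where $\kappa>0$ is fixed. We write $\omega(x):=(\omega_{x,x+e_i})_{1\le i\le d}$. The law of an environment and its expectation are $\bP$ and $\bE$.

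Given a Euclidean unit vector $u$ and $\lambda\ge0$, let $P^\lambda_x$ be the law of the Markov chain $(X_n)$ that starts at $x$ and has transition probabilities
\[
p(x,y)=\frac{\omega_{xy}e^{\lambda u\cdot(y-x)}}{\sum_{y'\sim x}\omega_{xy'}e^{\lambda u\cdot(y'-x)}},\qquad y\sim x .
\]
Its expectation is $E^\lambda_x$; the dependence on $\omega$ is suppressed. The chain is reversible for the measure $\pi(x):=\sum_{y\sim x}\omega_{xy}e^{\lambda u\cdot(x+y)}$.
\end{notations}

\begin{background}\label{facts}
We shall use three standard facts about the case $\lambda=0$.

(A) (See \cite{HSC,Delmotte}.) For every configuration and all $n\ge1$,
\begin{equation}\label{gauss}
P^0_x(X_n=y)\le Cn^{-d/2}\exp(-c|x-y|^2/n),
\end{equation}
with constants depending only on $d$ and $\kappa$.

(B) (See \cite{KV,DFGW,Biskup}.) Give $\omega$ the law whose $\bP$-density is proportional to $\sum_{y\sim0}\omega_{0y}$, run the walk from $0$, and let $\hat E$ be the joint expectation. The environments seen from the walk, together with the steps, form a stationary ergodic sequence. There is an additive functional $M_n$ of that sequence, with square-integrable increments, which is a $P^0_0$-martingale for almost every $\omega$. It satisfies $(X_n-M_n)/\sqrt n\to0$ in probability, and
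\[
\Sigma=\hat E[M_1M_1^T]=\hat E[M_1X_1^T].
\]

(C) The variational formula for $\Sigma$ (see \cite{DFGW,Biskup}) gives the harmonic and arithmetic mean bounds: for $\zeta\in\R^d$,
\begin{equation}\label{VR}
\sum_i\frac{\zeta_i^2}{\bE[1/\omega_{0,e_i}]}\ \le\ (\zeta\cdot\Sigma\zeta)\sum_i\bE[\omega_{0,e_i}]\ \le\ \sum_i\zeta_i^2\,\bE[\omega_{0,e_i}].
\end{equation}
\end{background}

\begin{notations}
For two $\sigma$-fields, $\alpha(\cdot,\cdot)$ is the supremum of $|\bP(A\cap B)-\bP(A)\bP(B)|$ over events $A$ in the first and $B$ in the second. The coefficient $\beta(\cdot,\cdot)$ is the total variation distance between their joint law and the product of the marginal laws. Put $\cF(S):=\sigma(\omega(x),x\in S)$, and define
\[
\alpha(n):=\sup_{m\ge n}\alpha\bigl(\cF(Q(m)),\cF(Q(2m)^c)\bigr),\qquad
\beta(n):=\sup_{m\ge n}\beta\bigl(\cF(Q(m)),\cF(Q(2m)^c)\bigr).
\]
One has $\alpha(n)\le\beta(n)$. If the range of dependence is finite, both vanish for large $n$.
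\end{notations}

\section{The counterexamples --- an arbitrary mobility}\label{sc3}

For comparison, here is the known result for independent conductances. The existence of the velocity is due to Shen \cite{Shen}.

\begin{theorem}[Gantert, Guo, and Nagel \cite{GGN}]\label{thmGGN}
Suppose the conductances of an environment are independent and identically distributed. Then for each $\lambda>0$, $X_n/n$ converges almost surely to a nonrandom vector $v(\lambda)$, and $v(\lambda)/\lambda\to\Sigma u$ as $\lambda\to0+$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thmA}
Suppose $\gamma>1$, $\nu>0$, and $\eps>0$. Suppose $a:\N\to(0,1]$ is nonincreasing and
\begin{equation}\label{nonDini}
\sum_{k=1}^\infty a(2^k)=\infty .
\end{equation}
Then there exists an environment on $\Z^d$ with the following properties:

\noindent(i) Every conductance belongs to $\{1,\gamma,\nu\}$.

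\noindent(ii) $\beta(n)\le a(n)$ for all $n\in\N$, and $\beta(\cF(\{0\}),\cF(Q(n)^c))=O((\log n)^2/n)$.

\noindent(iii) The operator norm of $\Sigma-d^{-1}I$ is at most $\eps$.

\noindent(iv) Let $u=e_1$. For every $\lambda>0$ and almost every $\omega$,
\begin{equation}\label{velocity}
\lim_{n\to\infty}\frac{X_n}{n}=v(\lambda):=\frac{\nu\sinh\lambda}{\nu\cosh\lambda+d-1}\,e_1\qquad P^\lambda_0\text{-a.s.}
\end{equation}
\end{theorem}

\begin{remark}
(A) The mobility in (iv) is $\nu(\nu+d-1)^{-1}e_1$. Its length can be any number in $(0,1)$. By (iii), the Einstein relation fails whenever $\nu\ne1$ and $\eps$ is small enough. Taking $\nu=\gamma$ gives two-valued examples with arbitrarily small contrast.

(B) Condition (\ref{nonDini}) allows $a(n)$ to be of order $1/\log n$, or of order $1/(\log n\log\log n)$. The second statement in (ii) shows that covariances of single conductances decay at nearly the rate $1/n$.

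(C) Long, rare structures have produced other counterexamples in random media. Bramson, Zeitouni, and Zerner \cite{BZZ} used them against the directional zero--one law for non-reversible walks, where local drifts can be prescribed freely. Ziliotto \cite{Z} used them against homogenization of nonconvex Hamilton--Jacobi equations. Here the walk is reversible and the conductances are bounded above and below, so the confining drift has to come from the external force. A staircase pattern of conductances converts part of that force into a sideways drift (Lemma \ref{channel}).
\end{remark}

\section{Faster mixing --- logarithmic rates}\label{sc4}

The next theorem shows that the rates in Theorem \ref{thmA} cannot be improved by much.

\begin{theorem}\label{thmB}
Suppose an environment satisfies
\begin{equation}\label{Dini}
\sum_{k=1}^\infty\alpha(2^k)^{1/q}<\infty\quad\text{for some }q>d.
\end{equation}
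Then for each unit vector $u$ there are numbers $\delta(\lambda)$, tending to $0$ as $\lambda\to0+$, such that for each $\lambda>0$ and almost every $\omega$,
\[
\limsup_{n\to\infty}E^\lambda_0\Bigl|\frac{X_n}{\lambda n}-\Sigma u\Bigr|\le\delta(\lambda).
\]
In particular, if the velocity $v(\lambda)$ exists for all small $\lambda>0$, then $v(\lambda)/\lambda\to\Sigma u$.
\end{theorem}

\begin{corollary}
Consider environments with $\beta(n)=O((\log n)^{-p})$ in which the velocity exists. If $p>d$, all of them satisfy the Einstein relation. If $p\le1$, some do not.
\end{corollary}

\begin{remark}
Two matters are not settled here. Theorem \ref{thmB} does not assert that the velocity exists for fixed $\lambda$. Also, we do not know what happens for $1<p\le d$.
\end{remark}

\section{Preliminaries}\label{sc5}

Sub-section 5A is used in both proofs, Sub-section 5B in that of Theorem \ref{thmA}, and Sub-section 5C in that of Theorem \ref{thmB}.

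\step{Sub-section 5A: Forward motion in an arbitrary configuration.}
Estimates of the following kind are well known; compare \cite{Shen}.

\begin{lemma}\label{forward}
Let $\omega$ be any configuration, and let $\lambda>0$.

(I) The transition operator $P$ has norm at most $1-\kappa^2\lambda^2e^{-\lambda}/(2d)$ on $\ell^2(\pi)$.

(II) Let $u=e_1$. There are $v_0\in(0,1)$, $C$, and $c$, depending only on $d,\kappa,\lambda$, such that for all $x$ and $N$,
\[
P^\lambda_x\bigl((X_n-x)\cdot e_1\le v_0n\text{ for some }n\ge N\bigr)\le Ce^{-cN}.
\]
\end{lemma}

\begin{proof}
Let $f$ have finite support, and put $g(x):=f(x)e^{\lambda u\cdot x}$. For $y=x+e_i$,
\[
e^{\lambda u\cdot(x+y)}(f(x)-f(y))^2\ge(e^{\lambda u_i}-1)g(x)^2+(e^{-\lambda u_i}-1)g(y)^2 .
\]
Sum over edges and use $2\cosh s-2\ge s^2$. This gives
\[
\langle f,(I-P)f\rangle_\pi\ge\kappa\lambda^2\sum_xg(x)^2\ge\frac{\kappa^2\lambda^2e^{-\lambda}}{2d}\|f\|_\pi^2 .
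\]
The lattice is bipartite, so the spectrum of $P$ is symmetric. Thus (I) holds.

For $u=e_1$ it follows that
\[
P^\lambda_x(X_n=y)\le(\pi(y)/\pi(x))^{1/2}\|P\|^n\le Ce^{\lambda(y_1-x_1)-cn}.
\]
Take $v_0:=\min\{1/2,c/(2\lambda)\}$. Sum over the at most $(2n+1)^d$ reachable sites with $y_1-x_1\le v_0n$, and then over $n\ge N$.
\end{proof}

\step{Sub-section 5B: The channel.}
Here $u=e_1$, $\lambda>0$ is fixed, and constants depend only on $d,\gamma,\nu,\lambda$.

\begin{definition}
For $k\in\N$, the configuration $\omega^k$ is defined as follows.

\noindent(a) If $|x_2|\le k$, the edge from $x$ to $x+e_1$ has conductance $\nu$.

\noindent(b) If $|x_2|>k$ and $x_1+x_2$ is even, the edges from $x$ to $x+e_1$ and to $x+\mathrm{sgn}(x_2)e_2$ have conductance $\gamma$.

\noindent(c) All other edges have conductance $1$.

Given $k$ and a configuration $\omega$, a site is a ``channel site'' if $\omega$ and $\omega^k$ agree on its $2d$ edges. It is a ``staircase site'' if in addition $|x_2|\ge k+2$. A ``core site'' is any site whose two edges parallel to $e_1$ have conductance $\nu$ and whose other edges have conductance $1$.
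\end{definition}

Channel sites with $|x_2|\le k$ are core sites. The mean step from a core site is the vector $v(\lambda)$ in (\ref{velocity}).

\begin{lemma}\label{channel}
There are positive constants $\theta,t_0,C$ such that the following hold for all $k$, $\omega$, and $x$.

(I) Suppose $\psi:\R\to\R$ has Lipschitz constant at most $1/t_0$, and put $\eta(y):=|y_2|-\psi(y_1)$. Then for $s\ge0$,
\[
P^\lambda_x\bigl(\exists n:\ \eta(X_n)\ge\eta(x)+s\text{ and }X_0,\dots,X_{n-1}\text{ are staircase sites}\bigr)\le e^{-\theta(s-1)}.
\]

(II) Suppose $\sigma\le N$ is a stopping time such that $X_n$ is a channel site for all $n<\sigma$. Then
\[
E^\lambda_x\bigl|\{n<\sigma:X_n\text{ is not a core site}\}\bigr|\le C(|x_2|+1+N/k).
\]
\end{lemma}

\begin{proof}
Put $\cA f(x):=\sum_{y\sim x}\omega^k_{xy}e^{\lambda(y_1-x_1)}(f(y)-f(x))$. At a channel site, $Pf-f$ is $\cA f$ divided by a number lying between $2$ and $C$. Define
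\[
Z_+:=\gamma e^\lambda+e^{-\lambda}+\gamma+1,\qquad Z_-:=e^\lambda+\gamma e^{-\lambda}+\gamma+1,\qquad h:=\frac{2(\gamma-1)}{Z_++Z_-}.
\]
Then $Z_+>Z_-$ and $0<h<1$. Let $g(x):=|x_2|+h\mathbf 1\{x_1+x_2\text{ even}\}$.

Suppose $|x_2|\ge k+2$. Then $\cA g(x)$ equals $\gamma-1-hZ_+$ if $x_1+x_2$ is even, and $1-\gamma+hZ_-$ if it is odd. In both cases,
\begin{equation}\label{drift}
\cA g(x)=-(\gamma-1)\frac{Z_+-Z_-}{Z_++Z_-}<0 .
\end{equation}
Take $t_0\ge1$ large. At staircase sites, the function $g(x)-\psi(x_1)$ then has mean increment at most $-c$, and its increments are bounded by $2$. So for small $\theta$, the function $\exp(\theta(g(x)-\psi(x_1)))$ is superharmonic at those sites. Optional stopping gives (I).

For (II), let $\eps_0:=1/(24\gamma e^\lambda)$ and
\[
\Phi(x):=\begin{cases}x_2^2/k,&|x_2|\le k,\\ k+\tfrac12+\eps_0(g(x)-k-1),&|x_2|>k.\end{cases}
\]
Then $0\le\Phi(x)\le|x_2|+1$. There are four cases.

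If $|x_2|<k$, then $\cA\Phi=2/k$.

If $|x_2|=k$, then $\cA\Phi\le(\frac12+\eps_0)-(2-\frac1k)\le0$.

If $|x_2|=k+1$, the inward edge contributes at most $-\frac12$, and the other edges together contribute at most $6\eps_0\gamma e^\lambda=\frac14$.

If $|x_2|\ge k+2$, then $\cA\Phi=\eps_0\cA g$, and (\ref{drift}) applies.

\noindent Hence $P\Phi-\Phi\le1/k-c\mathbf 1\{|x_2|>k\}$ at channel sites. Optional stopping gives (II).
\end{proof}

\step{Sub-section 5C: Weak forces.}
Here $u$ is arbitrary and $0<\lambda\le1$. Put
\begin{equation}\label{rtau}
r:=\lceil1/\lambda\rceil,\qquad\tau:=r^2 .
\end{equation}
Constants depend only on $d$ and $\kappa$, and also on $A\in\N$ when written $C_A$.

Let $\Delta_i$ be $u\cdot(X_{i+1}-X_i)$ minus its conditional mean under $P^0_x$ given $X_i$. On the first $n$ steps, the density of $P^\lambda_x$ with respect to $P^0_x$ is
\[
G_n=\prod_{i<n}\frac{e^{\lambda\Delta_i}}{E^0_x[e^{\lambda\Delta_i}\mid X_i]} .
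\]
The denominators are at least $1$, so Hoeffding's lemma gives
\begin{equation}\label{G2}
E^0_x[G_n^2]\le e^{2\lambda^2n}.
\end{equation}

\begin{lemma}\label{weak}
(I) In every configuration, $E^\lambda_x[\max_{n\le A\tau}|X_n-x|^2]\le C_Ar^2$.

(II) In every configuration, if $Q$ is a cube of side $sr$ with $s\ge1$, then
\[
\sum_{i\ge0}P^\lambda_x(X_{i\tau}\in Q)\le Cs\quad\text{for all }x.
\]

(III) In every environment, $\bE\,|\lambda E^\lambda_0[X_{A\tau}]-A\Sigma u|^2\to0$ as $\lambda\to0+$.
\end{lemma}

Statement (III) is a form of the theorem of Lebowitz and Rost \cite{LR}, and we follow their method.

\begin{proof}
By the strong Markov property and (\ref{gauss}),
\begin{equation}\label{maximal}
P^0_x\Bigl(\max_{i\le n}|X_i-x|\ge2s\Bigr)\le2\sup_{y,\ i\le n}P^0_y(|X_i-y|\ge s)\le Ce^{-cs^2/n}.
\end{equation}
Now (I) follows from (\ref{G2}) and the Cauchy--Schwarz inequality.

For (II), note that $P^\lambda_x(X_\tau=y)^2\le P^0_x(X_\tau=y)\,E^0_x[G_\tau^2;X_\tau=y]$. By (\ref{gauss}), $P^0_x(X_\tau=y)\pi(x)/\pi(y)\le Cr^{-d}$. Hence
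\[
\sum_yP^\lambda_x(X_\tau=y)^2/\pi(y)\le Cr^{-d}/\pi(x).
\]
Also $\pi(Q(x,sr))\le Cr^de^{Cs}\pi(x)$. By Lemma \ref{forward}(I) and the Cauchy--Schwarz inequality in $\ell^2(\pi)$,
\[
P^\lambda_x(|X_{i\tau}-x|\le sr)\le\min\{1,Ce^{Cs-ci}\},\qquad i\ge1 .
\]
Summing gives (II) for $x\in Q$. The strong Markov property gives it for all $x$.

For (III), put $N_n:=\sum_{i<n}\Delta_i$. Then $\log G_n=\lambda N_n-\frac12\lambda^2\langle N\rangle_n+O(n\lambda^3)$. Apply Background \ref{facts}(B), the ergodic theorem, and the martingale central limit theorem. For almost every $\omega$, the pair $(\lambda M_{A\tau},\log G_{A\tau})$ converges in law under $P^0_0$ to $(\mathbf M,\mathbf N-\frac12\mathrm{Var}\,\mathbf N)$. Here $(\mathbf M,\mathbf N)$ is centered Gaussian, with
\[
\mathrm{Cov}(\mathbf M,\mathbf N)=A\hat E[M_1\Delta_0]=A\Sigma u .
\]
Every sequence $\lambda\to0$ has a subsequence along which $M$ may be replaced by $X$ in this statement, for almost every $\omega$. By (\ref{G2}) and (\ref{maximal}), $\lambda X_{A\tau}G_{A\tau}$ is bounded in $L^{3/2}(P^0_0)$ by $C_A$. So along the subsequence,
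\[
\lambda E^\lambda_0[X_{A\tau}]\to E\bigl[\mathbf M\exp(\mathbf N-\tfrac12\mathrm{Var}\,\mathbf N)\bigr]=A\Sigma u
\]
almost surely and boundedly. This proves (III).
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sc6}

Steps 1--3 construct the environment and verify (i)--(iii). Steps 4--7 show that the driven walk spends asymptotically all of its time at core sites.

\step{Step 1. The parameters.}
The building blocks will be indexed by ``generations'' $j\in\N$. Generation $j$ uses a finite interval $I_j$ of integers, called its ``types''. Put $t_j:=1+\lfloor j^{1/7}\rfloor$. Then
\begin{equation}\label{tj}
\sum_j\Bigl(\frac1{jt_j}+\frac{t_j^6}{j^2}\Bigr)<\infty .
\end{equation}
For a type $k\in I_j$, the relevant lengths are
\[
R_k:=2^k,\qquad H_k:=t_jR_k,\qquad\ell_k:=t_j^3R_k,\qquad L_k:=t_j^7R_k .
\]
Let $\delta_0\in(0,1)$ be a small number, to be fixed in Step 3, and put $D_0:=1$. Given $D_{j-1}$, choose $I_j$ and positive numbers $w_k$, $k\in I_j$, such that
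\begin{equation}\label{param}
\min I_j\ge100+\exp(jD_{j-1}),\qquad w_k\le\delta_0t_j^{-11}a(2L_k),\qquad\sum_{k\in I_j}w_k=\frac1j .
\end{equation}
This is possible because (\ref{nonDini}) and the monotonicity of $a$ give $\sum_ka(2t_j^72^k)=\infty$. Then put
\[
D_j:=\max_{k\in I_j}\ell_k,\qquad\rho_k:=\frac{w_k}{R_k\ell_kL_k^{d-2}} .
\]
The intervals $I_j$ are disjoint and increasing. Both $\ell_k$ and $L_k$ at least double from one type to the next.

When a type $k\in I_j$ is understood, we drop its subscript and write $t:=t_j$ and $D:=D_{j-1}$. Note that $2\le t\le k$, $D\le k$, and $k^9\le R$.

\step{Step 2. The construction.}

\step{Sub-step 2A. Funnels.}
For a type $k$, put
\[
\psi(s):=\max\{R-s/t,\,0\},\qquad\eta(x):=|x_2|-\psi(x_1).
\]
Define three subsets of $\Z^d$, in which $i$ runs over $3,\dots,d$:
\begin{align*}
B_k&:=\{x:\ D\le x_1\le\ell-D,\ \ 0\le\eta(x)\le k^2,\ \ |x_i|\le L-D\},\\
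S_k&:=\{x:\ 0\le x_1\le\ell,\ \ \eta(x)\le k^2+2D,\ \ |x_i|\le L\},\\
V_k&:=\{x:\ |x_1|\le2\ell,\ \ |x_2|\le2\ell,\ \ |x_i|\le2L\}.
\end{align*}
In the first two coordinates, $B_k$ is a thin letter Y lying on its side. Its two arms meet at level $H$, and its stem continues almost to level $\ell$. The set $S_k$ adds a margin and the region between the arms. One has
\begin{equation}\label{nest}
B_k+Q(D)\subset S_k,\qquad S_k+Q(\ell)\subset V_k .
\end{equation}
Let $W_k$ be the set of $x\in S_k$ such that $x_1\le2H$, or $x_1\ge\ell-k^4$, or $|x_i|\ge L-k^4$ for some $i\ge3$.

Let $\xi(z,k)$, for $z\in\Z^d$ and all types $k$, be independent Bernoulli variables with means $\rho_k$. A pair $(z,k)$ with $\xi(z,k)=1$ is a ``funnel''. Its ``body'', ``halo'', ``vicinity'', and ``rim'' are $z+B_k$, $z+S_k$, $z+V_k$, and $z+W_k$. The funnels of generation $j$ form the $j$th building block.

We have
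\[
\rho_k|S_k+Q(k^9)|\le C\rho_k(HR+\ell k^9)L^{d-2}=Cw_k(t^{-2}+k^92^{-k}).
\]
This is summable over all types, by (\ref{tj}) and (\ref{param}). By the Borel--Cantelli lemma, almost surely each site lies in only finitely many halos, and
\begin{equation}\label{far}
\text{for all but finitely many $k$, no halo of type $k$ meets $Q(k^9)$.}
\end{equation}
Let $J(x)$ be the largest generation of a funnel whose halo contains $x$, or $0$ if there is none.

\step{Sub-step 2B. The environment.}
Rank the funnels by type, and break ties by the lexicographic order of $z$. If $x$ lies in some body, let $(z,k)$ be the highest-ranked funnel whose body contains $x$, and put
\[
\omega(x):=\omega^k(x-z).
\]
Otherwise put $\omega(x):=(1,\dots,1)$. This is a translation-equivariant function of a field that is i.i.d.\ over sites, so it is strictly stationary and ergodic. Statement (i) is clear.

Both $\omega(x)$ and $J(x)$ depend only on the $\xi(z,k)$ with $z_1\le x_1$. The transition probabilities at $x$ involve only $\omega(x)$ and the $\omega(x-e_i)$, so the same is true of them.

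\step{Sub-claim 2C.}
{\it Let $(z,k)$ be a funnel of generation $j$. Suppose $J(x)\le j$, and $x$ is in the vicinity of no other funnel of generation $j$. Then $\omega(y)=\omega^k(y-z)$ for every $y\in(z+B_k)\cap Q(x,\ell_k)$.}

\smallskip
Suppose the body of a higher-ranked funnel $(z',k')$ meets $Q(x,\ell_k)$. If its generation is $j'>j$, then $D_{j'-1}\ge\ell_k$, and (\ref{nest}) puts $x$ in its halo. If its generation is $j$, then $\ell_{k'}\ge\ell_k$, and (\ref{nest}) puts $x$ in its vicinity. Both are excluded, which proves the sub-claim.

\step{Step 3. Proof of (ii) and (iii).}
Let $S,S'$ be sets of sites, and let $p$ be the probability that some body meets both. If all such funnels are deleted, the configurations on $S$ and on $S'$ become independent. The deletion changes the joint law and each marginal law by at most $p$. Hence $\beta(\cF(S),\cF(S'))\le3p$.

A body of type $k$ can meet both $Q(m)$ and $Q(2m)^c$ only if $m\le2L_k$. In that case, by (\ref{param}),
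\[
\rho_k|B_k+Q(m)|\le C\rho_kL^{d-1}(k^2+m)=Cw_kt^{11}\frac{k^2+m}{L}\le C\delta_0a(m)\frac{k^2+m}{L_k},
\]
where $C$ depends only on $d$. Over these types, $\sum k^2/L_k\le6$ and $\sum m/L_k\le4$. So if $\delta_0$ is small, then $\beta(n)\le a(n)$ for all $n$.

Next, $\rho_k|B_k|\le Cw_kk^2/R\le C\delta_0(\log L_k)^2/L_k$. Summing over the types with $2L_k\ge n$ gives the second statement in (ii). Summing over all types gives $\bP(\omega(0)\ne(1,\dots,1))\le C\delta_0$. By (\ref{VR}), statement (iii) holds for small $\delta_0$. Fix such a $\delta_0$.

\step{Step 4. The funnels as seen from the walk.}
From now on, $\lambda>0$ is fixed, and constants may depend on $d,\gamma,\nu,\lambda$. The letter $\mathbf P$ denotes the joint law of $\xi$ and the walk started at $0$.

\step{Sub-step 4A. Regular levels.}
For $m\ge0$, let $T_m$ be the first time at which the walk is at level $m$, and put $Y_m:=X_{T_m}$. For $m<0$, put $T_m:=m$ and $Y_m:=me_1$. Then $|Y_m-Y_{m'}|\le|T_m-T_{m'}|$ for all integers $m,m'$.

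By Lemma \ref{forward}(II), the increments $T_{m+1}-T_m$ have uniformly exponential conditional tails. So they are stochastically dominated by an i.i.d.\ sequence with all moments, and there is $C_0\ge1$ such that almost surely
\begin{equation}\label{T2}
\limsup_M\frac{T_M}{M}\le\limsup_M\frac1M\sum_{m=0}^{M-1}(T_{m+1}-T_m)^2\le C_0 .
\end{equation}

For an integer $\Lambda>6C_0$, call $m\ge0$ ``$\Lambda$-regular'' if $|T_m-T_{m'}|\le\Lambda|m-m'|$ for all $m'\in\Z$. If $M$ is large and $0\le m\le M$, this inequality holds for all $|m'|>2M$ by (\ref{T2}). Apply the Hardy--Littlewood maximal inequality to the increments of $T$ on $[-2M,2M]$. It shows that almost surely
\begin{equation}\label{irregular}
\text{the levels that are not $\Lambda$-regular have upper density at most $C/\Lambda$.}
\end{equation}

\step{Sub-step 4B. Recentering.}
For $m\ge0$, let $\cG_m$ be generated by the walk up to time $T_m$ and the $\xi(z,k)$ with $z_1\le m$. By Sub-step 2B, the $\xi(z,k)$ with $z_1>m$ are independent of $\cG_m$. Put
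\[
\xi'(z,k):=\xi(z+Y^\perp_{z_1-1},\,k).
\]
On levels $z_1\le0$, $\xi'$ equals $\xi$. On level $m+1\ge1$, it is $\cG_{m+1}$-measurable, and its conditional law given $\cG_m$ is the law of $\xi$ on that level. Hence $\xi'$ has the same law as $\xi$.

For $U\subset\Z^d$, let
\[
U^\Lambda:=\{x+y:\ x\in U,\ y\in\Z^d,\ y_1=0,\ |y|\le\Lambda(|x_1|+1)\}.
\]
Suppose $m$ is $\Lambda$-regular, $(z,k)$ is a funnel, and $Y_m\in z+U$. Then the site $z':=z-Y^\perp_{z_1-1}$ satisfies
\begin{equation}\label{shear}
\xi'(z',k)=1\quad\text{and}\quad me_1\in z'+U^\Lambda .
\end{equation}
Distinct funnels give distinct pairs $(z',k)$. Counting sites, we get
\begin{align}
\rho_k|V_k^\Lambda|&\le C_\Lambda\rho_k\ell^2L^{d-2}=C_\Lambda w_kt^3,\label{volV}\\
\rho_k|W_k^\Lambda|&\le C_\Lambda\rho_k\bigl(H^2+k^4\ell+\ell^3/L\bigr)L^{d-2}\le C_\Lambda w_k/t.\label{volW}
\end{align}
The three terms in (\ref{volW}) correspond to the three parts of $W_k$.

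\step{Sub-step 4C. Two rare sets of levels.}
Let $O_j$ be the set of $m\ge0$ such that $Y_m$ is in a vicinity of generation $j$. Let $O_i^*$ be the set of $m\ge0$ such that, for some $j>i$, $Y_m$ is in a rim of generation $j$ or in the vicinities of two funnels of generation $j$.

Apply (\ref{shear}) and the ergodic theorem for the shift of $\xi'$ by $e_1$. By (\ref{irregular}), (\ref{volV}), and (\ref{volW}), the upper densities of $O_j$ and $O_i^*$ are almost surely at most
\[
\frac C\Lambda+C_\Lambda\frac{t_j^3}{j}\qquad\text{and}\qquad\frac C\Lambda+C_\Lambda\sum_{j>i}\Bigl(\frac1{jt_j}+\frac{t_j^6}{j^2}\Bigr)
\]
respectively. The last term uses the independence of distinct coordinates of $\xi'$. Since $\Lambda$ is arbitrary, (\ref{tj}) shows that almost surely
\begin{equation}\label{rare}
\text{the upper densities of $O_j$ and $O_j^*$ tend to $0$ as $j\to\infty$.}
\end{equation}

\step{Step 5. The later generations take over.}
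Fix $i\in\N$, and let $F_i:=\{m\ge0:J(Y_m)\le i\}$. We shall prove that
\begin{equation}\label{takeover}
F_i\text{ has density }0\text{ almost surely.}
\end{equation}
Let $E_{m,k}$ be the event that $m\in F_i$ and $F_i$ has no element in $(m,m+v_0\ell_k/2]$. Let $O'_j\subset O_j$ be defined like $O_j$, but using for each $m$ only the funnels with $z_1\le m$. Then $E_{m,k}\in\cG_{m+\ell_k}$ and $\{m\in F_i\setminus O'_j\}\in\cG_m$.

\step{Sub-claim 5A.}
{\it There is $j_1>i$ such that for $j\ge j_1$, $k\in I_j$, and $m\ge0$,}
\[
\mathbf P(E_{m,k}\mid\cG_m)\ge\frac{w_k}{4\ell_k}\qquad\text{on }\{m\in F_i\setminus O'_j\}.
\]

Consider the sites $z$ such that $x:=Y_m-z$ satisfies $x_1=-1$, $|x_2|\le R/2$, and $|x_3|,\dots,|x_d|\le L/2$. There are at least $RL^{d-2}$ of them. For each, consider the event that $(z,k)$ is a funnel, and is the only one of generation $j$ whose vicinity contains $Y_m$.

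These events are disjoint. On $\{m\notin O'_j\}$, each has conditional probability at least $\rho_k(1-Ct_j^3/j)$, by (\ref{volV}). For large $j$, their union therefore has conditional probability at least $w_k/(2\ell_k)$.

Now fix all of $\xi$, and the walk up to $T_m$, so that one of these events occurs and $m\in F_i$. It suffices to show that $E_{m,k}$ then has probability at least $1/2$. Sub-claim 2C applies at $Y_m$. Use coordinates centered at $z$, and count time from $T_m$.

For $n\le R/4$, the walk has $|x_2|\le3R/4\le\psi(x_1)$, so $\eta(X_n)\le0$. By Lemma \ref{forward}(II), outside an event of probability $Ce^{-cR}$,
\begin{equation}\label{ahead}
(X_n-X_0)\cdot e_1>v_0n\quad\text{for all }n\ge R/4 .
\end{equation}
Assume (\ref{ahead}), with $j$ large. For $R/4\le n\le\ell/2$, the walk has $D+1\le x_1\le\ell-D-1$ and $|x_3|,\dots,|x_d|\le L-D-1$. Hence at every time $n\le\ell/2$ with $k+2\le\eta(X_n)\le k^2-1$, the site $X_n$ and its neighbors are in the body, and $X_n$ is a staircase site.

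The function $\eta$ changes by at most $1$ per step. So in order to exceed $k^2-1$ by time $\ell/2$, it must rise by at least $k^2-k-4$ along a run of staircase sites. Apply Lemma \ref{channel}(I) at each possible starting time of the run. The total probability of this, or of a failure of (\ref{ahead}), is at most
\[
\ell\,e^{-\theta(k^2-k-5)}+Ce^{-cR}.
\]
Since $\ell\le k^32^k$, this is at most $1/2$ for large $j$.

Outside these events, the walk gains more than $v_0\ell/2$ levels by time $\ell/2$, and it first reaches each of them inside the halo. At those sites $J\ge j>i$. So $E_{m,k}$ occurs, and the sub-claim is proved.

\step{Sub-step 5B.}
Fix $j_2\ge j_1$, and let $K:=I_{j_1}\cup\dots\cup I_{j_2}$. For $m\in F_i$, let $g_m\le\infty$ be the distance to the next element of $F_i$. Since the $\ell_k$ at least double,
\[
\sum_{k\in K}\ell_k\mathbf 1_{E_{m,k}}\le\min\{4g_m/v_0,\ 2D_{j_2}\}.
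\]
Hence
\[
\sum_{m<M}\sum_{k\in K}\ell_k\mathbf 1_{E_{m,k}}\le4M/v_0+2D_{j_2}.
\]
For each $k$, the variables $\mathbf 1_{E_{m,k}}-\mathbf P(E_{m,k}\mid\cG_m)$ are bounded martingale differences along each residue class modulo $\ell_k$. So their averages over $m<M$ tend to $0$ almost surely.

Let $f$ and $o_j$ be the upper densities of $F_i$ and $O_j$. Let $M\to\infty$ along a sequence realizing $f$. Sub-claim 5A and (\ref{param}) give
\[
\sum_{j=j_1}^{j_2}\frac{f-o_j}{4j}\le\frac4{v_0}.
\]
This holds for every $j_2$. Since $o_j\to0$ and $\sum1/j=\infty$, we must have $f=0$. This proves (\ref{takeover}).

\step{Step 6. Inside a halo, the walk is usually in the core.}
Call $m\ge0$ ``spoiled'' if the walk visits a non-core site during $[T_m,T_{m+1})$. Let $\eps_1\in(0,1)$. We shall prove that for all large $i$, almost surely,
\begin{equation}\label{spoiled}
\text{the spoiled levels outside $F_i\cup O_i^*$ have upper density at most $3C_0\eps_1$.}
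\end{equation}
In this step $\xi$ is fixed and satisfies (\ref{far}). Let $p_0>0$ be a lower bound for all nearest-neighbor transition probabilities. Choose $s_0\in\N$ with $e^{-\theta(s_0-1)}\le1/4$.

\step{Sub-step 6A. Episodes.}
Suppose $m\notin F_i\cup O_i^*$. Then $j:=J(Y_m)>i$. The site $Y_m$ lies in the halo of a unique funnel $(z,k)$ of generation $j$, and not in its rim. Sub-claim 2C applies at $Y_m$.

Use coordinates centered at $z$. The site $Y_m$ has $|x_2|\le k^2+2D$. Since it is outside the rim, every site of $Q(Y_m,2k^3)$ with $|x_2|<k^2$ is a channel site.

At each such time $T_m$, we start an ``episode'', unless one is already in progress. It has two stages.

(1) As long as $|x_2|>k^2-s_0$, we check whether the next step decreases $|x_2|$. If it does not, the episode ends with that step. This stage takes at most $2D+s_0$ steps, and may be empty.

(2) Once $|x_2|\le k^2-s_0$, the episode continues for $k^3$ further steps, or until $|x_2|=k^2$ if that happens sooner.

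Let $\sigma\ge1$ be the number of steps, so that the episode occupies the times in $[T_m,T_m+\sigma)$. For large $i$ we have $\sigma\le2k^3$. Let $U$ be $1$ plus the number of those times at which the walk is at a non-core site.

\step{Sub-step 6B. One episode.}
Expectations here are conditional on the walk up to the start of the episode. Lemma \ref{channel}(II), applied to stage (2), gives
\[
E[U]\le1+2D+s_0+C(2k^2+1)\le Ck^2 .
\]
Stage (2) is reached with probability at least $p_0^{2D+s_0}$. To reach $|x_2|=k^2$ during that stage, the walk needs a run of staircase sites along which $|x_2|$ rises. Either the run begins at once and rises by at least $s_0$, or it begins at $|x_2|=k+2$. By Lemma \ref{channel}(I) with $\psi=0$, the probability of this is at most
\[
\tfrac14+k^3e^{-\theta(k^2-k-3)}\le\tfrac12
\]
for large $i$. Hence $E[\sigma]\ge\frac12p_0^{2D+s_0}k^3$. By (\ref{param}), $k\ge e^{jD}$. So for all large $i$,
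\begin{equation}\label{ratio}
\frac{E[U]}{E[\sigma]}\le C(p_0^{-2}e^{-j})^D\le\eps_1 .
\end{equation}

\step{Sub-step 6C. All episodes.}
At most $N$ episodes start before time $N$. By (\ref{far}), if $N$ is large, all of them have $k^9\le N$, and so $|U-\eps_1\sigma|\le3N^{1/3}$. By (\ref{ratio}), the successive values of $U-\eps_1\sigma$ are supermartingale differences.

By Azuma's inequality, their sum over these episodes exceeds $\eps_1N$ with probability at most $\exp(-c\eps_1^2N^{1/3})$. The lengths of these episodes add up to at most $N+2N^{1/3}$. By the Borel--Cantelli lemma, almost surely $\sum U\le3\eps_1N$ for all large $N$.

Let $m<M$ be spoiled and outside $F_i\cup O_i^*$. The time $T_m$ belongs to an episode. So the interval $[T_m,T_{m+1})$ contains either a non-core time of that episode or its last time. These intervals are disjoint. Hence the number of such $m$ is at most $\sum U$, with $N=T_M$. Now (\ref{spoiled}) follows from (\ref{T2}).

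\step{Step 7. Proof of (iv).}
Combine (\ref{rare}), (\ref{takeover}), and (\ref{spoiled}). Let $i\to\infty$ and then $\eps_1\to0$. Almost surely, the spoiled levels have density $0$.

Since $T_M\ge M$, the number of non-core times before $M$ is at most the sum of $T_{m+1}-T_m$ over the spoiled $m<M$. By (\ref{T2}) and the Cauchy--Schwarz inequality, this is $o(M)$.

The mean step from a core site is $v(\lambda)$, so the averages of the conditional mean steps converge to $v(\lambda)$. The walk minus the sum of its conditional mean steps is a martingale with bounded increments, and is therefore $o(n)$ almost surely. This gives (\ref{velocity}), and Theorem \ref{thmA} is proved. \qed

\section{Proof of Theorem \ref{thmB}}\label{sc7}

We divide space into cells of side of order $1/\lambda$. In most cells, the mean displacement is the one predicted by the Einstein relation. The mixing assumption will show that the walk spends little time in the other cells. The device of discarding sparse defects scale by scale is adapted from the ``islands of errors'' method; see e.g.\ \cite{DRS}.

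Fix $A\in\N$, and let $r,\tau$ be as in (\ref{rtau}). Constants do not depend on $\lambda$. They depend on $A$ only when written $C_A$.

\step{Step 1. Bad cells.}
Put $Z_i:=X_{i(A+1)\tau}$ and $m(x):=\lambda E^\lambda_x[Z_1-x]$. For $K\in\N$, put
\[
\tilde m(x):=\lambda E^\lambda_x\Bigl[Z_1-x;\ \max_{n\le(A+1)\tau}|X_n-x|<Kr\Bigr].
\]
This is $\cF(Q(x,Kr))$-measurable. By Lemma \ref{weak}(I), $|m|\le C_A$, and we can fix $K=K(A)$ such that always $|m-\tilde m|\le1$.

Let $f(y):=\lambda E^\lambda_y[X_{A\tau}-y]-A\Sigma u$. By the Markov property at time $\tau$ and Lemma \ref{weak}(I),
\[
|m(x)-A\Sigma u|\le C_1+E^\lambda_x|f(X_\tau)|,
\]
where $C_1$ does not depend on $A$. By (\ref{G2}) and (\ref{gauss}),
\[
\max_{|x|\le Kr}\bigl(E^\lambda_x|f(X_\tau)|\bigr)^2\le C_A\sum_yr^{-d}e^{-c|y|^2/r^2}|f(y)|^2 .
\]
By stationarity and Lemma \ref{weak}(III), the mean of the right side tends to $0$ as $\lambda\to0+$.

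The ``cells'' are the cubes $Krz+[0,Kr)^d$, $z\in\Z^d$. Call a cell ``bad'' if it contains a site $x$ with $|\tilde m(x)-A\Sigma u|>C_1+2$. We have shown that the probability $p(\lambda)$ that a given cell is bad tends to $0$. Also,
\begin{equation}\label{goodcell}
|m(x)-A\Sigma u|\le C_1+3\quad\text{outside the bad cells.}
\end{equation}

\step{Step 2. Weights of larger cubes.}

\step{Sub-step 2A. The parameters.}
Since $q>d$, we can fix an integer $b\ge2$ with $13^{dq}b^{d-q}\le1/4$. Put $C_2:=b^{dq+2d}$, and define
\[
\mu_0:=p(\lambda)+\lambda,\qquad\mu_{k+1}:=\tfrac12\mu_k+C_2\,\alpha(2^kr),\qquad\eps_k:=(4C_2\mu_k)^{1/q}.
\]
The function $s\mapsto s^{1/q}$ is subadditive. So (\ref{Dini}) gives
\begin{equation}\label{epssum}
\sum_{k\ge0}\eps_k\le C\Bigl(\mu_0^{1/q}+\sum_{k\ge0}\alpha(2^kr)^{1/q}\Bigr)\to0\quad\text{as }\lambda\to0+ .
\end{equation}
Assume that $\lambda$ is so small that $4C_2\mu_0\le1$.

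Put $s_k:=b^kKr$. A ``$k$-cube'' is a set $s_kz+[0,s_k)^d$ with $z\in\Z^d$, and $s_kz$ is its corner. For $k\ge1$, it consists of $b^d$ $(k-1)$-cubes, its ``children''. For a cell $Q$, let $w(Q)$ be $1$ if $Q$ is bad and $0$ otherwise. For a $k$-cube with $k\ge1$, put
\[
w'(Q):=\min\Bigl\{1,\ \frac1b\sum_{Q'\text{ child of }Q}w(Q')\Bigr\},\qquad w(Q):=w'(Q)\,\mathbf 1\{w'(Q)>\eps_k\}.
\]

\step{Sub-claim 2B.}
{\it Every $k$-cube satisfies $\bE[w(Q)^q]\le\mu_k$.}

\smallskip
This is clear for $k=0$. Assume it for some $k$. Then $\bP(w(Q)>0)\le1/(4C_2)$ for every $k$-cube. For $k=0$ this holds by the choice of $\lambda$, and for $k\ge1$ by Markov's inequality.

The weight of a $k$-cube with corner $z$ is $\cF(Q(z,2s_k))$-measurable. Call two $k$-cubes ``distant'' if their corners are more than $6s_k$ apart. The covariance of two $[0,1]$-valued random variables is at most the $\alpha$-coefficient of their $\sigma$-fields. So for distant $Q,Q'$,
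\[
\bE\bigl[w(Q)^q\mathbf 1\{w(Q')>0\}\bigr]\le\frac{\mu_k}{4C_2}+\alpha(2^kr).
\]

Let $Q^*$ be a $(k+1)$-cube, and consider a child of largest weight. The sum of the children's weights is at most $b^d$ times that weight. If every child distant from this one has weight $0$, the factor $b^d$ can be replaced by $13^d$. Hence, with sums over children,
\[
w(Q^*)^q\le\Bigl(\frac{13^d}{b}\Bigr)^q\sum_Qw(Q)^q+b^{dq}\sum_{Q,Q'\text{ distant}}w(Q)^q\mathbf 1\{w(Q')>0\}.
\]
The mean of the right side is at most $\frac14\mu_k+\frac14\mu_k+C_2\alpha(2^kr)=\mu_{k+1}$. This proves the sub-claim.

\smallskip
Let $\bar w_k$ be the total weight of the $2^d$ $k$-cubes with corners in $\{0,-s_k\}^d$. By (\ref{epssum}), $\sum\mu_k<\infty$. So Sub-claim 2B gives $\bar w_k\to0$ almost surely. Fix an $\omega$ for which this holds.

\step{Step 3. The time spent in bad cells.}
For a set $S$ of sites, put $\Gamma(S):=\sup_x\sum_{i\ge0}P^\lambda_x(Z_i\in S)$. This set function is monotone and subadditive. By Lemma \ref{weak}(II), there is a constant $C_A^*$ such that $\Gamma(Q)\le C_A^*b^k$ for every $k$-cube $Q$.

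For a cell $Q$, let $B(Q)$ be $Q$ if it is bad, and empty otherwise. For a $k$-cube with $k\ge1$, let $B'(Q)$ be the union of the sets $B(Q')$ over its children. If $w'(Q)>\eps_k$, put $B(Q):=B'(Q)$. Otherwise put $B(Q):=\emptyset$, and say that $B'(Q)$ is ``discarded at stage $k$''. Induction on $k$ gives
\begin{equation}\label{content}
\Gamma(B'(Q))\le C_A^*b^kw'(Q),\qquad\Gamma(B(Q))\le C_A^*b^kw(Q).
\end{equation}

Given $n$, let $k(n)$ be the least $k$ with $s_k>n(A+1)\tau$. For fixed $\lambda$, $b^{k(n)}=O(n)$. The points $Z_0,\dots,Z_{n-1}$ lie in the $2^d$ cubes that define $\bar w_{k(n)}$. Each bad cell in such a cube $Q$ either lies in $B(Q)$, or was discarded at some stage $k\le k(n)$. By (\ref{content}), the expected number of visits to cells of the first kind is at most $C_A^*b^{k(n)}\bar w_{k(n)}=o(n)$.

The number of $k$-cubes visited by $Z_0,\dots,Z_{n-1}$ is at most
\[
C\Bigl(1+s_k^{-1}\sum_{i<n}|Z_{i+1}-Z_i|\Bigr).
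\]
By Lemma \ref{weak}(I), its mean is at most $C_A(1+nb^{-k})$. Apply the strong Markov property at the first visit to each $k$-cube, and use (\ref{content}). The expected number of visits before time $n$ to the sets discarded at stage $k$ is then at most $C_A\eps_k(b^k+n)$.

Since $\eps_k\to0$, we have $\sum_{k\le k(n)}\eps_kb^k=o(n)$. Altogether,
\begin{equation}\label{badtime}
\limsup_{n\to\infty}\frac1n\sum_{i<n}P^\lambda_0(Z_i\text{ is in a bad cell})\le C_A\sum_k\eps_k .
\end{equation}

\step{Step 4. Conclusion.}
By Lemma \ref{weak}(I), $\lambda Z_n-\sum_{i<n}m(Z_i)$ is a martingale whose increments are bounded in $L^2$. So (\ref{goodcell}) and (\ref{badtime}) give
\[
\limsup_{n\to\infty}E^\lambda_0\Bigl|\frac{\lambda Z_n}{n}-A\Sigma u\Bigr|\le C_1+3+C_A\sum_k\eps_k .
\]
Divide by $(A+1)\lambda^2\tau$, and recall that $\lambda^2\tau\to1$. The steps of the walk are bounded, so the times between multiples of $(A+1)\tau$ do not affect the limit.

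Define $\delta(\lambda)$ as the essential supremum over $\omega$ of $\limsup_nE^\lambda_0|X_n/(\lambda n)-\Sigma u|$. By (\ref{epssum}),
\[
\limsup_{\lambda\to0+}\delta(\lambda)\le\frac{C_1+3+|\Sigma u|}{A+1}.
\]
Since $A$ was arbitrary, $\delta(\lambda)\to0$, and Theorem \ref{thmB} is proved. \qed

\end{document}
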